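\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ext}{{\textstyle\bigwedge^2}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cd}{cd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
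\newtheorem{rem}[thm]{Remark}

\title{Class field towers with infinite third cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the finiteness of the cohomology of the Galois group $\cG_K$ of the maximal unramified pro-$p$-extension of a number field $K$.
The group $H^1(\cG_K,\F_p)$ is finite by class field theory, and $H^2(\cG_K,\F_p)$ is finite by a theorem of Shafarevich.
We prove that finiteness fails in the next degree: for every odd prime $p$, there are infinitely many $K$ such that $\cG_K$ has cohomological dimension three and $H^3(\cG_K,\F_p)$ is infinite.
For these fields, the minimal resolution of $\Z_p$ over $\Z_p[[\cG_K]]$ is not of finite type, and the module of norm-compatible units in the tower is not finitely generated.
The proof realizes a Rips extension, and then a fibre product, exactly as Galois groups with bounded tame ramification.
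\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The letter $p$ always denotes an odd prime number.
For a number field $K$ and a finite set $S$ of finite primes of $K$, let $G_S(K)$ be the Galois group of the maximal pro-$p$-extension of $K$ unramified outside $S$.
We put $\cG_K=G_\emptyset(K)$, the Galois group of the $p$-class field tower of $K$.

We are concerned with the question whether the groups $H^n(G_S(K),\F_p)$ are finite for all $n$.
Equivalently, we ask whether all terms of the minimal free resolution of $\Z_p$ over $\Z_p[[G_S(K)]]$ are finitely generated.
The answer is affirmative for $n=1$ by class field theory, and for $n=2$ by the work of Shafarevich \cite{Sha63}.
If $S$ contains the $p$-adic primes, then $\cd G_S(K)\leq 2$ (see \cite[Chapter X]{NSW08}), so there is nothing more to prove.

Much less is known if $S$ contains no $p$-adic prime.
Golod and Shafarevich \cite{GS64} showed that the group can then be infinite.
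Labute \cite{Lab06} found the first such groups of cohomological dimension two, and Schmidt \cite{Sch07, Sch10} proved that one can always reach dimension two by adding finitely many tame primes to $S$.
Recently Vogel \cite{Vog26} exhibited imaginary quadratic fields for which $\cG_K$ is mild, and so has dimension two.
In all these cases the cohomology is finite in every degree.
To our knowledge, the general question has remained open for every $n\geq 3$.

Our main theorem gives a negative answer, in the lowest possible degree and with $S=\emptyset$.

\begin{thm}\label{thm:main}
For every odd prime $p$, there are infinitely many number fields $K$ such that
\[
\cd \cG_K=3
\quad\text{and}\quad
\dim_{\F_p}H^3(\cG_K,\F_p)=\infty .
\]
\end{thm}

The theorem has a consequence for units.
Put $\cE_K=\varprojlim_{K'}(\cO_{K'}^\times\otimes\Z_p)$, where $K'$ runs over the finite layers of the $p$-class field tower of $K$ and the transition maps are the norms.

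\begin{cor}\label{cor:units}
For the fields $K$ constructed in the proof of Theorem \ref{thm:main}, the $\Z_p[[\cG_K]]$-module $\cE_K$ is not finitely generated.
\end{cor}

\begin{rem}
\begin{itemize}
\item[(1)]
The degree can be fixed. If $p^m\geq 4000$, we obtain infinitely many fields of degree $6p^{m+2}$ when $p\neq 3,23$, and of degree $10p^{m+2}$ when $p=3,23$.
\item[(2)]
The groups $\cG_K$ in the theorem are finitely presented and torsion-free. They have finite cohomological dimension, but no Euler--Poincar\'e characteristic.
\item[(3)]
We do not treat $p=2$. The absence of the $p$-th roots of unity from our fields is essential in Lemma \ref{lem:oneprime}.
\end{itemize}
\end{rem}

The first finitely presented discrete group whose third homology is not finitely generated was found by Stallings \cite{Sta63}.
Our group-theoretic model is a later one: the construction of Rips \cite{Rip82}, followed by a fibre product as in \cite{BBMS00}.
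We produce a fibre product $G_1\times_Q G_2$ in which $\Ker(G_1\to Q)$ is finitely generated but not finitely presented, while $\Ker(G_2\to Q)$ is not finitely generated.

The difficulty is that the Chebotarev density theorem controls only the leading terms of the relations of a Galois group, whereas a fibre product requires exact relations.
We obtain them from extensions of degree prime to $p$.
Such an extension can enlarge the unit group without changing the Galois group (Lemma \ref{lem:coprime}), and the relations attached to the new units are then available for later use.
This is in the spirit of the use of Minkowski units for finite towers by Ozaki \cite{Oza11} and by Hajir, Maire and Ramakrishna \cite{HMR24}.

Sections \ref{sec:alg} and \ref{sec:arith} contain the algebraic and arithmetic tools.
In \S\ref{sec:state} we state a structure theorem and deduce Theorem \ref{thm:main} and Corollary \ref{cor:units} from it.
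The structure theorem is proved in \S\S\ref{sec:primes}--\ref{sec:pf}.

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Free products of cyclic groups}

Subgroups and generators are understood topologically, and $[x,y]=xyx^{-1}y^{-1}$.
For a pro-$p$ group $\Gamma$, we write $\Lambda(\Gamma)=\F_p[[\Gamma]]$, and $I_\Gamma$ for its augmentation ideal.
The group $H_n(\Gamma)=H_n(\Gamma,\F_p)$ is the Pontryagin dual of $H^n(\Gamma,\F_p)$.
A normal subgroup $N$ gives an exact sequence
\begin{equation}\label{eq:five}
H_2(\Gamma)\to H_2(\Gamma/N)\to H_1(N)_\Gamma\to H_1(\Gamma)\to H_1(\Gamma/N)\to 0 .
\end{equation}
A subset of $N$ generates $N$ as a normal subgroup if and only if it spans $H_1(N)_\Gamma$.

Let $S$ be a finite set, and let $\Phi$ be the free pro-$p$ product of cyclic groups $\langle\tau_v\rangle$ $(v\in S)$ of $p$-power orders $e_v>1$.
With $X_v=\tau_v-1$, we have $I_\Phi=\bigoplus_v\Lambda(\Phi)X_v$.
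For a quotient $\Gamma=\Phi/R$, put $\Lambda=\Lambda(\Gamma)$ and $\Lambda_v=\Lambda/\Lambda X_v^{e_v-1}$.
Computing $H_*(R)=H_*(\Phi,\Lambda)$, we obtain an exact sequence and an isomorphism
\begin{equation}\label{eq:fox}
0\to H_1(R)\to\bigoplus_{v\in S}\Lambda_v\to\Lambda\to\F_p\to0,
\qquad
H_2(R)\simeq\bigoplus_{v\in S}H_2(\langle\tau_v\rangle,\Lambda).
\end{equation}
If $[\tau_v,\sigma]\in R$, then its class in $H_1(R)$ is killed by $X_v^{e_v-1}=\sum_{i<e_v}\tau_v^i$, as one sees by expanding $[\tau_v^{e_v},\sigma]=1$.

Put $\Phi^{(2)}=\Phi^p[\Phi,\Phi]$ and $\Phi^{(3)}=\Phi^p[\Phi^{(2)},\Phi]$.
The images $\eps_v$ of the $\tau_v$ form a basis of $V=\Phi/\Phi^{(2)}$.
For $S'\subset S$, let $V_{S'}$ be the span of the $\eps_v$ with $v\in S'$.
Since $p$ is odd, commutators identify $\Phi^{(2)}/\Phi^{(3)}$ with $\ext V$.
The image of $r\in\Phi^{(2)}$ in $\ext V$ is called its \emph{quadratic part}.

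\subsection{Triangular presentations}

We need a variant, for free products of finite cyclic groups, of the criteria for mildness due to Anick \cite{Ani82}, Labute \cite{Lab06} and Schmidt \cite{Sch07}.

\begin{defn}\label{defn:tri}
A sequence $r_1,\dots,r_s\in\Phi^{(2)}$ is \emph{triangular} if there are a partition $S=\cA\sqcup\cB$ and subsets $\cA_j\times\cB_j\subset\cA\times\cB$ $(1\leq j\leq s)$, called blocks, with the following properties.
\begin{itemize}
\item[(a)]
The quadratic part of each $r_j$ has no component in $\ext V_\cA$.
\item[(b)]
The component in $V_{\cA_j}\otimes V_{\cB_j}$ of the quadratic part of $r_i$ is zero for $i>j$.
For $i=j$ it has the form $\alpha_j\otimes\beta_j$, where all coordinates of $\alpha_j\in V_{\cA_j}$ and $\beta_j\in V_{\cB_j}$ are nonzero.
\item[(c)]
Either $\#\cA_j=\#\cB_j=2$, or $r_j=[\tau_v,\sigma]$ for some $v$ and $\sigma$, where one of $\cA_j,\cB_j$ is $\{v\}$ and the other has two elements.
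We call $r_j$ \emph{global} in the first case and \emph{local at $v$} in the second.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:tri}
Suppose that $R$ is normally generated by a triangular sequence $r_1,\dots,r_s$, and let $\Gamma=\Phi/R$.
Put $P_j=\Lambda$ if $r_j$ is global, and $P_j=\Lambda_v$ if $r_j$ is local at $v$.
\begin{itemize}
\item[(1)]
The classes of the $r_j$ define an isomorphism $\bigoplus_jP_j\simeq H_1(R)$.
\item[(2)]
Each $\tau_v$ has order $e_v$ in $\Gamma$.
An element of $\Gamma$ whose image in $V$ lies in $V_\cB$ and has two nonzero coordinates is of infinite order.
\item[(3)]
The group $H_n(\Gamma)$ is finite for every $n$.
An open normal subgroup meeting every $\langle\tau_v\rangle$ trivially has cohomological dimension at most two.
\end{itemize}
\end{prop}

\begin{proof}
We filter by the powers of the augmentation ideal, and write $h(-)\in\Z[[z]]$ for Hilbert series.
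Inequalities between series are coefficientwise.
The algebra $U=\gr\Lambda(\Phi)=\F_p\langle X_v\rangle/(X_v^{e_v})$ is the free product of the subalgebras $U_\cA$ and $U_\cB$ generated by the two sets of variables.
Let $I_\cA$ and $I_\cB$ be their augmentation ideals.
Put $w_v=(z-z^{e_v})/(1-z^{e_v})$, so that $h(UX_v)=w_vh(U)$ and $h(U)^{-1}=1-\sum_vw_v$.
Put $h_j=z^2$ if $r_j$ is global and $h_j=zw_v$ if $r_j$ is local at $v$, and set
\[
\Pi=1-\sum_vw_v+\sum_jh_j .
\]

We first show that $h(\gr\Lambda)\leq\Pi^{-1}$.
The algebra $\gr\Lambda$ is a quotient of $U$ in which the quadratic parts vanish, $\eps_v\wedge\eps_{v'}$ being read as $X_vX_{v'}-X_{v'}X_v$.
Let $\rho_j$ be the sum of the terms of type $X_aX_b$ $(a\in\cA,\ b\in\cB)$ in the $j$-th quadratic part, and put
\[
J=\sum_jU_\cA\rho_jU_\cB\ \subset\ I_\cA\otimes I_\cB=\bigoplus_{(a,b)\in\cA\times\cB}U_\cA X_a\otimes X_bU_\cB .
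\]
The projection to the summands in the $j$-th block kills $U_\cA\rho_iU_\cB$ for $i>j$, and maps $U_\cA\rho_jU_\cB$ onto $U_\cA\alpha_j\otimes\beta_jU_\cB$.
If $\cA_j=\{a,a'\}$, then $u\alpha_j=0$ implies $uX_a=uX_{a'}=0$, hence $u=0$.
The same applies to $\beta_j$ on the other side.
Therefore $h(J)\geq h(U_\cA)h(U_\cB)\sum_jh_j$.

Let $W$ be a bigraded complement of $J$ in $I_\cA\otimes I_\cB$.
With $\mathsf{T}$ denoting the tensor algebra, we have $U=U_\cB\otimes\mathsf{T}(I_\cA\otimes I_\cB)\otimes U_\cA$.
Each monomial determines a word in the two letters $\cA,\cB$, and we order the words of a given length lexicographically with $\cB<\cA$.
By (a), in $\gr\Lambda$ a product with a factor in $J$ can be rewritten in terms of monomials with smaller words.
Hence $U_\cB\otimes\mathsf{T}(W)\otimes U_\cA$ spans $\gr\Lambda$, and
\[
h(\gr\Lambda)\leq\frac{h(U_\cA)h(U_\cB)}{1-h(W)}\leq\Pi^{-1}.
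\]
In each degree where equality holds, $U_\cA$ and $U_\cB$ embed in $\gr\Lambda$.

We now prove equality by induction. Let $n\geq1$ and assume equality in degrees $<n$.
We claim that $h(\gr\Lambda_v)$ and $h(\gr\Lambda)w_v/z$ agree in degrees $<n$.
The connected Hopf algebra $\gr\Lambda$ is free over the Hopf subalgebra $\F_p[X_v]/(X_v^f)$ generated by the primitive element $X_v$ (see \cite[Theorem 4.4]{MM65}).
If $f=e_v$, the claim follows by lifting a homogeneous basis.
If $f<e_v$, the induction hypothesis gives $f\geq n$, so $e_v-1\geq n$ and the claim is trivial.

Put $C_2=\bigoplus_jP_j$, $C_1=\bigoplus_v\Lambda_v$ and $I=I_\Gamma$.
The surjection $C_2\to H_1(R)$ and \eqref{eq:fox} give an exact sequence
\[
C_2/I^{n-1}C_2\overset{d_n}{\longrightarrow}C_1/I^nC_1\to\Lambda/I^{n+1}\to\F_p\to0 .
\]
By the claim, $1+\dim\Ker d_n$ is the sum of the coefficients of $h(\gr\Lambda)\Pi$ in degrees $\leq n$.
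This sum equals $1-c$, where $c\geq0$ is the coefficient of $z^n$ in $\Pi^{-1}-h(\gr\Lambda)$.
Thus $c=0$ and $d_n$ is injective.
This completes the induction, and (1) follows in the limit.

Assertion (2) holds because $U_\cA$ and $U_\cB$ embed in $\gr\Lambda$, and a linear form with two nonzero coordinates is not nilpotent in $U_\cB$.
Finally, $0\to C_2\to C_1\to\Lambda\to\F_p\to0$ is a resolution by finite sums of modules induced from finite modules over $\{1\}$ or $\langle\tau_v\rangle$. This gives (3).
\end{proof}

\subsection{Adding a generator}

\begin{lem}\label{lem:add}
In Proposition \ref{prop:tri}, assume that every $r_j=[\tau_{v_j},\sigma_j]$ is local.
Let $\Phi'$ be the free pro-$p$ product of $\Phi$ and a group $\langle\theta\rangle$ of order $p$.
Let $\sigma_j'\in\Phi'$ map to $\sigma_j$ when $\theta$ is killed, and let $\sigma\in\Phi'$ have image of infinite order in $\Gamma$.
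Let $R'\subset\Phi'$ be normally generated by the $[\tau_{v_j},\sigma_j']$ and $[\theta,\sigma]$, and put $N=\Ker(\Phi'/R'\to\Gamma)$.
\begin{itemize}
\item[(1)]
The class of $\theta$ defines an isomorphism $\Lambda/\Lambda(\sigma-1)\simeq H_1(N)$.
\item[(2)]
The $\Lambda$-module $H_2(N)$ is generated by the image of $H_2(\langle\theta\rangle)$.
\item[(3)]
The kernel $N^0$ of the natural map $\Phi'/R'\to\Gamma\times\langle\theta\rangle$ is a free pro-$p$ group.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde N\subset\Phi'$ be the preimage of $N$.
By \eqref{eq:fox} for $\Phi'\to\Gamma$, we have $H_1(\widetilde N)=H_1(R)\oplus\Lambda\theta$, and $H_2(\widetilde N)$ is generated by the image of $H_2(\langle\theta\rangle)$.
The relators define maps
\[
\bigoplus_jP_j\oplus\Lambda\twoheadrightarrow H_1(R')_{\widetilde N}\to H_1(R)\oplus\Lambda\theta .
\]
The composite is triangular.
Its diagonal entries are the isomorphism in Proposition \ref{prop:tri}(1) and right multiplication by $1-\sigma$, which is injective since $\sigma$ has infinite order.
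So the second arrow is injective with cokernel $\Lambda/\Lambda(\sigma-1)$.
Now (1) and (2) follow from \eqref{eq:five}.

For (3), let $\widetilde N^0$ be the preimage of $N^0$. By \eqref{eq:fox} we have $H_2(\widetilde N^0)=0$.
Put $\Lambda'=\Lambda(\Gamma\times\langle\theta\rangle)$.
By \eqref{eq:five}, the vanishing of $H_2(N^0)$ follows from the injectivity of the map
\[
\bigoplus_j\Lambda'_{v_j}\oplus\Lambda'/(\theta-1)^{p-1}\to\bigoplus_v\Lambda'_v\oplus\Lambda'/(\theta-1)^{p-1}
\]
defined by the relators.
Filter both sides by the powers of the central element $\theta-1$.
On the graded pieces of degree $<p-1$ we recover the injective map considered above, and in degree $p-1$ we get the injection $\bigoplus_jP_j\to\bigoplus_v\Lambda_v$.
This proves (3).
\end{proof}

\section{Galois groups with bounded ramification}\label{sec:arith}

\subsection{Presentations}

Let $E$ be a number field with absolute Galois group $G_E$.
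Let $S,T$ be disjoint finite sets of primes $v$ of $E$ with norm $Nv\equiv1\pmod p$.
We define $\Omega_S^T(E)$ as the quotient of $G_{S\cup T}(E)$ by the $p$-th powers of the inertia groups above $S$, and we put $\Omega_S(E)=\Omega_S^\emptyset(E)$.
If $p$ does not divide the class number $h_E$, then any choice of one inertia generator $\tau_v$ for each $v\in S$ generates $G_S(E)$.

We recall the theorem of Shafarevich and Koch (\cite[Chapters 6 and 11]{Koc02}, see also \cite[\S 10.7]{NSW08}).

\begin{thm}\label{thm:koch}
Assume $p\nmid h_E$ and $\mu_p\not\subset E$.
Take a minimal presentation of $G_S(E)$, and lift an inertia generator and a Frobenius element at each $v\in S$ to elements $\tau_v,\sigma_v$ of the free pro-$p$ group.
Then the relation subgroup is normally generated by the elements $\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-Nv}$ $(v\in S)$ together with at most
\[
\dim_{\F_p}\Ker\Big(\cO_E^\times/p\to\bigoplus_{v\in S}(\cO_E/v)^\times/p\Big)
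\]
further elements.
\end{thm}

Once we impose $\tau_v^{e}=1$ with $e\mid Nv-1$, the relator at $v$ can be written as $[\tau_v,\sigma_v]$.
Its normal closure does not change if $\sigma_v$ is replaced by a power prime to $p$.

\subsection{Extensions of degree prime to $p$}

We use the same symbol for a prime and for the prime above it in an extension where it is inert.

\begin{lem}\label{lem:coprime}
Let $E'/E$ be a finite extension, not necessarily Galois, of degree prime to $p$, with $p\nmid h_{E'}$.
Assume that the primes in $S$ are inert in $E'$ and that $\dim H_1(\Omega_S(E))=\#S$.
Then the natural map $\Omega_S(E')\to\Omega_S(E)$ is an isomorphism.
\end{lem}

\begin{proof}
The map is surjective.
Both groups are generated by $\#S$ inertia groups, so it is bijective on $H_1$, and the inertia groups in both have order $p$.
Let $E_\infty/E$ be the extension with group $\Omega_S(E)$.
The kernel $N$ is then the Galois group of an unramified extension of $E'E_\infty$.

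Suppose $N\neq1$, and take a nonzero character $\xi\colon N\to\F_p$ invariant under $\Omega_S(E')$.
The corestriction of $\xi\in H^1(E'E_\infty,\F_p)$ to $E_\infty$ is unramified by the double coset formula, hence zero.
Write $\F_p[G_E/G_{E'}]=\F_p\oplus W$, where $W$ is the kernel of the augmentation.
By Shapiro's lemma, $\xi$ lies in $H^1(E_\infty,W)^{\Omega_S(E)}$.
This group equals $H^1(E,W)$, because $H^0(E_\infty,W)=0$.
Hence $\xi$ extends to a character of $G_{E'}$, which necessarily factors through $\Omega_S(E')$.
This contradicts the bijectivity on $H_1$.
\end{proof}

\subsection{Embedding problems with one new prime}

The following is a form of the method of auxiliary primes, which goes back to Scholz and Reichardt. The cohomological argument is like those in \cite{Ram02}.

\begin{lem}\label{lem:oneprime}
Let $1\to A\to\Gamma'\to\Gamma\to1$ be an extension of finite groups, where $A$ is an $\F_p[\Gamma]$-module generated by one element $a$.
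Let $\gamma\in\Gamma$ fix $a$.
Assume $\mu_p\not\subset E$, and let $\phi\colon G_E\to\Gamma$ be a surjection whose field is linearly disjoint from $E(\mu_p)$.
Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those where $\phi$ ramifies, and let $\phi_v'\colon G_{E_v}\to\Gamma'$ $(v\in\Sigma)$ be local lifts of $\phi$.

Then there are a prime $w\notin\Sigma$ with $Nw\equiv1\pmod p$ and a lift $\phi'\colon G_E\to\Gamma'$ of $\phi$, unramified outside $\Sigma\cup\{w\}$, with the following properties.
The restriction of $\phi'$ at each $v\in\Sigma$ is $A$-conjugate to $\phi_v'$.
At a suitable place above $w$, the inertia group has image $\langle a\rangle$ under $\phi'$, and the Frobenius element has image $\gamma$ under $\phi$.
\end{lem}

\begin{proof}
Put $A^*=\Hom(A,\mu_p)$, and let $E'$ be the compositum of $E(\mu_p)$ and the field of $\phi$.
The group $\Gal(E'/E)$ has a central subgroup of order prime to $p$ which acts on $A^*$ by a nontrivial character.
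Hence $H^1(E,A^*)\to\Hom(G_{E'},A^*)$ is injective.
In particular, no nonzero class in $H^1(E,A^*)$ is locally trivial everywhere, and by Poitou--Tate duality the same holds for $H^2(E,A)$.
So $\phi$ has a lift $\psi$.

Enlarge $\Sigma$ so that $\psi$ is unramified outside $\Sigma$, choosing unramified lifts $\phi'_v$ at the new places.
For $v\in\Sigma$, let $c_v\in H^1(E_v,A)$ be the difference of $\phi_v'$ and $\psi$.
On the finite group $\cH\subset H^1(E,A^*)$ of classes unramified outside $\Sigma$, the local pairings define a functional $f(h)=\sum_{v\in\Sigma}\langle c_v,h_v\rangle\in\F_p$.

Take $g_0\in G_{E(\mu_p)}$ with $\phi(g_0)=\gamma$.
For $g\in G_{E'}g_0$, the value $h(g)(a)\in\mu_p$ depends only on the class $h\in\cH$.
If $h\neq0$, then $h(G_{E'})$ is a nonzero submodule of $A^*$, so it does not annihilate the generator $a$.
It follows that $h\mapsto h(g)(a)$ runs through all of $\Hom(\cH,\mu_p)$ as $g$ runs through $G_{E'}g_0$.
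Choose $g$ for which this functional is $f$, for some identification $\mu_p\simeq\F_p$.
By the Chebotarev density theorem, choose $w\notin\Sigma$ with Frobenius element $g$ in the extension of $E'$ cut out by $\cH$.

Let $c_w\in H^1(E_w,A)/H^1_{\mathrm{ur}}(E_w,A)$ send a tame inertia generator to $a$.
Its pairing with $h\in\cH$ is $h(g)(a)$, up to a nonzero constant independent of $h$.
Changing the inertia generator, we may assume that this pairing is $-f$.
By the Poitou--Tate sequence, there is a global class $c$, unramified outside $\Sigma\cup\{w\}$, which induces all the $c_v$ and $c_w$.
We take for $\phi'$ the twist of $\psi$ by $c$.
\end{proof}

\section{The main results}\label{sec:state}

\subsection{Setting}\label{ss:set}

Let $C$ be the cubic field of discriminant $-23$ if $p\neq3,23$, and the quintic field of discriminant $1609$ (see \cite{Hun57}) if $p=3,23$.
Put $n=[C:\Q]$ and $i=\sqrt{-1}$.
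The field $C$ has exactly one real place, and $p$ divides neither $n$ nor its discriminant.

The root discriminant of $C(i)$ is $2\cdot23^{1/3}$ or $2\cdot1609^{1/5}$, which is less than $9$.
By the unconditional bounds of Odlyzko and Poitou \cite{Dia80}, every number field of degree at least $30$ has root discriminant greater than $10$.
Since $2np\geq30$, we get $p\nmid h_{C(i)}$.

Fix a power $P=p^m\geq4000$.

\begin{lem}\label{lem:rational}
There are distinct prime numbers $\ell$ and $q$, and a set $S_0$ of eight further primes, divided into pairs $\Sigma_j$ $(j\in\Z/4\Z)$, with the following properties.
All ten primes are inert in $C(i)$.
We have $\ell\equiv1\pmod P$, $q\equiv-1\pmod p$, and $v\equiv1\pmod p$ for $v\in S_0$.
The set of $v'\in(S_0\cup\{\ell\})\setminus\{v\}$ modulo which $v$ is not a $p$-th power is
\[
\Sigma_{j+1}\cup\{\ell\}\ \text{ for }v\in\Sigma_j,
\qquad
\Sigma_1\ \text{ for }v=\ell,
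\qquad
\{\ell,b\}\ \text{ for }v=q,
\]
where $b\in\Sigma_2$.
There are infinitely many choices of $\ell$.
\end{lem}

\begin{proof}
The Galois closure of $C(i)$ has group $\mathfrak{S}_n\times\Z/2\Z$, and an element of order $2n$ gives inert primes.
This field is unramified at $p$ and its group has no quotient of order $p$.
So it is linearly disjoint over $\Q$ from every $p$-extension of $\Q(\mu_p)$.

We choose $\ell$ first, then the primes of $S_0$ one at a time, and finally $q$.
Whether a new prime is a $p$-th power modulo an earlier prime $v'$ is decided in the subfield of degree $p$ of $\Q(\mu_{v'})$.
For a new prime $\equiv1\pmod p$, the reverse condition is decided in $\Q(\mu_p,\sqrt[p]{v'})$.
The two families of extensions of $\Q(\mu_p)$ are independent, since $\Gal(\Q(\mu_p)/\Q)$ acts on their groups by different characters.
The Chebotarev density theorem therefore applies at each step.
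\end{proof}

Let $k$ be the subfield of $\Q(\mu_\ell)$ of degree $P$, and from now on put
\[
E=k(i),\qquad F=kC,\qquad L=kC(i),\qquad \Delta=\Gal(L/F).
\]
These fields are unramified at $p$, and the primes in $S_0\cup\{q\}$ are inert in $L/\Q$.
Exactly one prime ramifies in the $p$-extension $L/C(i)$, so $p\nmid h_L$ by \cite[Theorem 10.4]{Was97}.
Since $[L:E]$ and $[L:F]$ are prime to $p$, we also have $p\nmid h_Eh_F$.

Each $v\in S_0$ is the conductor of a character of order $p$ over $\Q$, and $q$ is the conductor of one over $\Q(i)$.
So Lemma \ref{lem:coprime} applies, and we may define
\begin{equation}\label{eq:Q}
Q=\Omega_{S_0}(L)=\Omega_{S_0}(E)=\Omega_{S_0}(F),
\qquad
G_2=\Omega_{S_0\cup\{q\}}(L)=\Omega_{S_0\cup\{q\}}(E).
\end{equation}
Fix a place above $q$, with inertia generator $\tau_q$, and let $D\subset Q$ be its decomposition group.
Put $N_2=\Ker(G_2\to Q)$, and let $\chi_q$ be a character of $G_2$ of order $p$ ramified only at $q$.

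\subsection{The statements}

We begin with the structure of $N_2$.

\begin{prop}\label{prop:N2}
The group $D$ is isomorphic to $\Z_p$ and has infinite index in $Q$.
The class of $\tau_q$ defines an isomorphism $\F_p[[Q/D]]\simeq H_1(N_2)$.
The $\Lambda(Q)$-module $H_2(N_2)$ is generated by the image of $H_2(\langle\tau_q\rangle)$.
The group $N_2\cap\Ker\chi_q$ is free.
\end{prop}

\begin{proof}
Put $e_\ell=P$, and $e_v=p$ for $v\neq\ell$.
Let $\widehat G_2$ be the quotient of $G_{S_0\cup\{\ell,q\}}(\Q(i))$ by the relations $\tau_v^{e_v}=1$, and let $\widehat Q$ be obtained from it by killing $\tau_q$.
As $\ell$ has ramification index $P$ in $E/\Q(i)$, the groups $G_2$ and $Q$ are the subgroups of $\widehat G_2$ and $\widehat Q$ fixing $E$.
In particular, $N_2=\Ker(\widehat G_2\to\widehat Q)$.

Since $\Z[i]^\times/p=0$, the $\tau_v$ are minimal generators, and by Theorem \ref{thm:koch} the only further relators of $\widehat G_2$ are the $[\tau_v,\sigma_v]$.
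The nonzero coordinates of the Frobenius elements in $H_1(\widehat Q)$ are listed in Lemma \ref{lem:rational}.
Take $\cA=\Sigma_1\cup\Sigma_3$ and $\cB=\Sigma_2\cup\Sigma_4\cup\{\ell\}$.
Give the relator at $v\in\Sigma_j$ the block formed by $\{v\}$ and $\Sigma_{j+1}$, and put the relator at $\ell$ last, with block $\Sigma_1\times\{\ell\}$.
This makes the presentation of $\widehat Q$ triangular.

By Proposition \ref{prop:tri}(2), $\widehat D=\langle\sigma_q\rangle\subset\widehat Q$ is isomorphic to $\Z_p$, so Lemma \ref{lem:add} applies with $\theta=\tau_q$.
Since $q$ is inert in $E$, we have $\widehat Q=Q\widehat D$ and $D=Q\cap\widehat D$.
Moreover, $\sigma_q$ centralizes $\tau_q$.
This gives all the assertions on $N_2$.
Finally, $D$ is not open, because open subgroups of $Q$ have finite abelianization by class field theory.
\end{proof}

For a finite set $S_1$ of further primes of $F$, inert in $L$ and of norm $\equiv1\pmod p$, we put
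\[
S=S_0\cup\{q\}\cup S_1,\qquad G=\Omega_S(L),\qquad G_1=\Omega_{S_0\cup S_1}(L).
\]
The following structure theorem is the core of the paper.

\begin{thm}\label{thm:str}
One can choose $S_1$ so that the following hold.
\begin{itemize}
\item[(1)]
The group $G_1$ has a triangular presentation on inertia generators $\tau_v$ $(v\in S_0\cup S_1)$ of order $p$.
\item[(2)]
The kernel of $G_1\to Q$ is generated as a subgroup by the $\tau_y$ $(y\in S_1)$.
If $H\subset G_1$ denotes the preimage of $D$, then $H_2(H)$ is infinite.
\item[(3)]
The natural map $G\to G_1\times_QG_2$ is an isomorphism.
\end{itemize}
\end{thm}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:units}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:str}(3), there is an extension $1\to N_2\to G\to G_1\to1$, in which $G_1$ acts on $H_*(N_2)$ through $Q$.
In its homology spectral sequence, Proposition \ref{prop:N2} and Shapiro's lemma give
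\[
E^2_{2,1}=H_2(G_1,\F_p[[G_1/H]])=H_2(H),
\]
which is infinite.
The only differentials involving this term come from $E^2_{4,0}=H_4(G_1)$ or go to $E^2_{0,2}=H_2(N_2)_Q$.
These two groups are finite, by Propositions \ref{prop:tri}(3) and \ref{prop:N2}.
Hence $H_3(G)$ is infinite.

Let $\chi\colon G_1\to\F_p$ send every $\tau_v$ to $1$, and let $K/L$ be the extension of degree $p^2$ cut out by $\chi$ and $\chi_q$.
Every prime in $S$ ramifies in $K/L$.
Therefore the extension of $L$ with group $G$ is the maximal unramified pro-$p$-extension of $K$, and $\cG_K$ is an open normal subgroup of $G$.
The groups $H_j(\cG_K)$ are finite for $j\leq2$.
If $H_3(\cG_K)$ were also finite, then $H_3(G)$ would be finite by the Hochschild--Serre spectral sequence.
So $H^3(\cG_K,\F_p)$ is infinite.

The group $\cG_K$ is an extension of $\Ker\chi$ by the free group $N_2\cap\Ker\chi_q$, and $\cd\Ker\chi\leq2$ by Proposition \ref{prop:tri}(3).
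Thus $\cd\cG_K=3$.
Since $\ell$ ramifies in $K$, varying $\ell$ gives infinitely many fields of degree $2np^{m+2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:units}]
We use the known relation between universal norms and \'etale cohomology (cf.~\cite{Sch07}).
Put $X=\Spec\cO_K$, and let $X_\infty\to X$ be the $p$-class field tower.
By Artin--Verdier duality \cite{Maz73}, we have $H^3(X,\F_p)=0$ because $\mu_p\not\subset K$.
Also, the dual of $H^2(\Spec\cO_{K'},\F_p)$ is an extension of $\mathrm{Cl}_{K'}[p]$ by $\cO_{K'}^\times/p$, and restriction is dual to the norm.
Since $\varprojlim\mathrm{Cl}_{K'}[p]=0$ in the tower, the dual of $H^2(X_\infty,\F_p)$ is $\cE_K/p$.
As $H^1(X_\infty,\F_p)=0$, the Hochschild--Serre spectral sequence gives a surjection
\[
H^2(X_\infty,\F_p)^{\cG_K}\to H^3(\cG_K,\F_p).
\]
Hence $(\cE_K/p)_{\cG_K}$ is infinite.
\end{proof}

\section{Prescribing the quadratic parts of the relations}\label{sec:primes}

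\subsection{Primes detecting the units}

Superscripts $\pm$ denote eigenspaces for $\Delta$.
By Dirichlet's theorem, the dimensions $u^\pm$ of $(\cO_L^\times/p)^\pm$ are
\begin{equation}\label{eq:ranks}
u^+=\frac{n+1}{2}P-1,\qquad u^-=\frac{n-1}{2}P .
\end{equation}
If a prime $t$ of $F$ is inert in $L$ and $Nt\equiv\pm1\pmod p$, then $\Delta$ acts on $(\cO_L/t)^\times/p\simeq\F_p$ by the sign $\pm$.
Every nonzero $\eta\in(\cO_L^\times/p)^\pm$ is nonzero modulo infinitely many such $t$.
Indeed, an element of $\Gal(L(\mu_p,\sqrt[p]{\eta})/F)$ which is nontrivial on $L$ and acts on $\mu_p$ by $\pm1$ centralizes the Kummer group.
So we can take it of order $2p$ and apply the Chebotarev density theorem.

We may therefore fix sets $T^\pm$ of $u^\pm$ such primes, outside $S_0\cup\{q\}$, for which
\[
\cO_L^\times/p\simeq\bigoplus_{t\in T}(\cO_L/t)^\times/p,
\qquad
\cO_F^\times/p\simeq\bigoplus_{t\in T^+}(\cO_F/t)^\times/p,
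\]
where $T=T^+\cup T^-$.
By class field theory, $G_T(L)=1$ and $G_{T^+}(F)=1$.
Thus $\Omega_S^T(L)$ is generated by inertia generators at $S$, and similarly for $\Omega_{S_0}^{T^+}(F)$.
Moreover, no further relators occur in Theorem \ref{thm:koch} for a set containing $T$ over $L$, or containing $T^+$ over $F$.

\subsection{The choice of $S_1$}

For the moment, let $S_1$ be an abstract finite set of labels, and put $S=S_0\cup\{q\}\cup S_1$.
Let $\Phi$ be the free pro-$p$ product of groups $\langle\tau_v\rangle$ $(v\in S)$ of order $p$.
Write $V=\Phi/\Phi^{(2)}=V_0\oplus V_1$ with $V_0=V_{S_0\cup\{q\}}$ and $V_1=V_{S_1}$.
We let $\Delta$ act on $\eps_q$ by $-1$, and trivially on the other $\eps_v$.

\begin{prop}\label{prop:choice}
Suppose we are given
\[
s_v\in V_1\quad(v\in S_0\cup\{q\}),\qquad
s_v\in V^+\quad(v\in S_1),\qquad
\omega_t\in(V_1\wedge V)^\pm\quad(t\in T^\pm).
\]
Then we can identify $S_1$ with a set of new primes of $F$, inert in $L$ and of norm $\equiv1\pmod p$, and choose a surjection $\Phi\to\Omega_S^T(L)$ sending each $\tau_v$ to an inertia generator at $v$, such that the following hold.
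\begin{itemize}
\item[(1)]
The map $V\to H_1(\Omega_S(L))$ is a $\Delta$-isomorphism.
\item[(2)]
A Frobenius element at $v\in S$ has a lift $\sigma_v\in\Phi$ whose image in $V$ is $s_v$ if $v\in S_1$, and lies in $s_v+V_0$ otherwise.
\item[(3)]
An inertia generator at $t\in T$ has a lift $r_t\in\Phi^{(2)}$ with quadratic part in $\omega_t+\ext V_0$.
\end{itemize}
\end{prop}

The elements $\lambda_v=[\tau_v,\sigma_v]$ $(v\in S)$ and $r_t$ $(t\in T)$ are then relators of $G=\Omega_S(L)$.

\begin{proof}
For an $\F_p[\Delta]$-module $V'$ and a submodule $Y\subset\ext V'$, let $M(V',Y)$ be the set $V'\times(\ext V'/Y)$ with the product
\[
(x,c)(x',c')=(x+x',\ c+c'+\tfrac12x\wedge x').
\]
This is a group of class at most two and exponent $p$, on which $\Delta$ acts.

Consider the maximal quotient of $\Omega^T_{S_0\cup\{q\}}(L)$ of class at most two and exponent $p$.
The characters mentioned before \eqref{eq:Q} show that its abelianization is $V_0$ and is unramified at $T$.
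By Theorem \ref{thm:koch}, its relations are spanned by the $\eps_v\wedge s_v^0$ $(v\in S_0\cup\{q\})$.
Here $s_v^0\in V_0^+$ is the image of the square of a Frobenius element over $F$.
Denoting this span by $Y_0$, and using that $\#\Delta$ is prime to $p$, we obtain a surjection
\[
\phi_0\colon G_F\to M(V_0,Y_0)\rtimes\Delta .
\]
By the tame relation, an inertia generator at $t\in T^\pm$ maps to the class of some $\omega_t^0\in(\ext V_0)^\pm$.
We replace $s_v$ by $s_v^0+s_v$ for $v\in S_0\cup\{q\}$, and $\omega_t$ by $\omega_t^0+\omega_t$.

For $S_0\cup\{q\}\subset S'\subset S$, let $\pi\colon V\to V_{S'}$ be the projection, and let $Y_{S'}$ be the span of the $\eps_v\wedge\pi s_v$ $(v\in S')$.
Put $M_{S'}=M(V_{S'},Y_{S'})$.
Adding one label at a time, we construct the primes in $S'$ and a surjection $\phi\colon G_F\to M_{S'}\rtimes\Delta$ lifting $\phi_0$ with the following properties.
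\begin{itemize}
\item
The restriction of $\phi$ to $G_L$ is unramified outside $S'\cup T$.
\item
For $v\in S'$, an inertia generator and a Frobenius element of $L$ at $v$ have images $\eps_v$ and $\pi s_v$ in $V_{S'}$.
\item
For $t\in T$, an inertia generator maps to the central element $\pi\omega_t$.
\end{itemize}

Suppose this is done for $S'$, and let $S''=S'\cup\{w\}$.
Since $Y_{S''}$ maps onto $Y_{S'}$, the kernel $A$ of $M_{S''}\to M_{S'}$ is generated by $a=(\eps_w,0)$ and its commutators.
So $A$ is elementary abelian, and $a$ generates it as a module.

We claim that local lifts with the required properties exist.
For $v\in S'$, the image of a Frobenius element of $F$ is the product of an involution $\delta_v$ and an element $g\in M_{S'}$ commuting with $\delta_v$.
The image $\tau$ of the inertia generator is centralized by $\delta_v$ if $v\neq q$, and inverted by it if $v=q$.
Lift $\delta_v$ to an involution.
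Then lift $\tau$ and $g$ to elements on which it acts in the same way, so that $\tau$ and $g^2$ have the required images in $V_{S''}$.
These two lifts commute by the definition of $Y_{S''}$, so the tame relation holds.
For $t\in T^\pm$, the required central element lies in the $\pm$-eigenspace, so any lift of the Frobenius element will do.
At the places above $2p\infty$, we lift so that the inertia group over $L$ still has trivial image.
This is possible because the quotient of the local Galois group by that inertia group has cohomological $p$-dimension at most one.

Let $\delta$ generate $\Delta$, and put $\gamma=(\frac12\pi s_w,0)\delta$.
It fixes $a$, because $\eps_w\wedge\pi s_w\in Y_{S''}$.
The field of $\phi$ is a $p$-extension of $L$, hence linearly disjoint from $F(\mu_p)$.
Lemma \ref{lem:oneprime} now provides the prime $w$ and the lift, which is surjective since its image contains $a$.
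The $\eps_w$-coordinate of the Frobenius element at $w$ can be adjusted by inertia.
This completes the induction.

For $S'=S$ we get (1) and (2).
We also get (3) modulo $Y_S$.
Multiplying $r_t$ by powers of the $\lambda_v$, which are trivial in $\Omega_S^T(L)$, removes this ambiguity.
\end{proof}

\section{Proof of Theorem \ref{thm:str}}\label{sec:pf}

\subsection{The data}\label{ss:data}

By Theorem \ref{thm:koch} applied to $E$, the group $Q$ is the quotient of the free product of its eight inertia groups by at most $8+(P-1)$ relators.
So the kernel of $\Omega_{S_0}^{T^+}(F)\to Q$ is normally generated by at most $P+7$ elements.
It is also normally generated by the inertia groups at $T^+$.
Hence the inertia groups at some subset $T_Q\subset T^+$ with $\#T_Q\leq P+7$ already generate it normally.
We put $T_1=T^+\setminus T_Q$, so that $\#T_1\geq P-8$ by \eqref{eq:ranks}.

Put $g=\lceil\sqrt{3P}\rceil+2$. Since $P\geq4000$, we have
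\[
(g-2)^2\geq\#T^+,\qquad \#T_1\geq32g+1,\qquad \#T^-\geq4g .
\]
Write $S_0=\{x_1,\dots,x_8\}$.
Let $S_1$ be the disjoint union of pairs $A_1,\dots,A_g,B_1,\dots,B_g$, and put $\alpha_j=\sum_{a\in A_j}\eps_a$ and $\beta_j=\sum_{b\in B_j}\eps_b$.
We set $s_q=0$ and define the other $s_v$ by the following table. Its last column will be used in \S\ref{ss:pf1}.
\[
\begin{array}{l|l|l}
v & s_v & \text{block}\\ \hline
v\in A_j\ \ (j=1\text{ or }j>10) & \beta_1 & \{v\}\times B_1\\
v\in A_2 & \beta_2 & \{v\}\times B_2\\
v\in A_{2+j}\ \ (1\leq j\leq8) & \beta_1+\eps_{x_j} & \{v\}\times B_1\\
v\in B_j\ \ (j\neq2) & \alpha_2 & A_2\times\{v\}\\
v\in B_2 & \alpha_1 & A_1\times\{v\}\\
v=x_j & \alpha_{2+j} & A_{2+j}\times\{v\}
\end{array}
\]
Assign distinct pairs $(j(t),j'(t))\in\{3,\dots,g\}^2$ to the primes $t\in T^+$, and set
\[
\omega_t=\alpha_{j(t)}\wedge\beta_{j'(t)}+\eta_t .
\]
Here $\eta_t$ runs through the elements $\eps_x\wedge\eps_y$ $(x\in S_0,\ y\in S_1)$ as $t$ runs through $32g$ of the primes in $T_1$, and $\eta_t=0$ for all other $t\in T^+$.
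Fix a prime $t_0\in T_1$ with $\eta_{t_0}=0$.
Finally, let $\omega_t$ run through the elements $\eps_y\wedge\eps_q$ $(y\in S_1)$ for $4g$ of the primes in $T^-$, and let it be zero for the others.

We apply Proposition \ref{prop:choice} to these data.
Let $\Phi_1$ and $\Phi_0$ be the free products of the $\langle\tau_v\rangle$ over $S_0\cup S_1$ and over $S_0$, viewed as quotients of $\Phi$.
We keep the same symbols for the images of $\lambda_v$ and $r_t$ in them.

\subsection{Proof of Theorem \ref{thm:str}(1)}\label{ss:pf1}

Take $\cA=\bigcup_jA_j$ and $\cB=S_0\cup\bigcup_jB_j$.
In $\Phi_1$, list first the $r_t$ $(t\in T^+)$ with blocks $A_{j(t)}\times B_{j'(t)}$, then the $\lambda_v$ $(v\in S_1)$, and last the $\lambda_v$ $(v\in S_0)$, with the blocks in the table.
The blocks are pairwise disjoint, and no quadratic part has a component in $\ext V_\cA$.
The only terms in $V_\cA\otimes V_\cB$ lying outside a relator's own block belong to $V_\cA\otimes V_{S_0}$, and no such term occurs in the last eight relators.
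So the sequence is triangular.
In particular, its quadratic parts are linearly independent.

By Proposition \ref{prop:choice}(1) and Lemma \ref{lem:coprime}, we have $G_1=\Omega_{S_0\cup S_1}(F)$.
By Theorem \ref{thm:koch} for $F$, the group $R_1=\Ker(\Phi_1\to G_1)\subset\Phi_1^{(2)}$ is normally generated by at most $\#S_0+\#S_1+u^+$ elements.
Our sequence has exactly this length and is linearly independent in $H_1(R_1)_{\Phi_1}$.
Hence it generates $R_1$ normally, which proves (1).

\subsection{Proof of Theorem \ref{thm:str}(2)}

Put $R_0=\Ker(\Phi_0\to Q)$.
By Theorem \ref{thm:koch}, the kernel of $\Phi_0\to\Omega_{S_0}^{T^+}(F)$ is normally generated by the $\lambda_v$ $(v\in S_0)$ and the tame relators at $T^+$.
The latter lie in $R_0^p[R_0,\Phi_0]$.
By the choice of $T_Q$, it follows that $R_0$ is normally generated by
\begin{equation}\label{eq:Qrel}
\lambda_v\quad(v\in S_0),\qquad r_t\quad(t\in T_Q).
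\end{equation}

Let $R'\subset\Phi_1$ be normally generated by our triangular sequence with $r_{t_0}$ omitted, and put $G'=\Phi_1/R'$.
Put $\widetilde N=\Ker(\Phi_1\to\Phi_0)$.
Since $R'$ maps onto $R_0$, the image $N'$ of $\widetilde N$ in $G'$ is the kernel of $G'\to Q$.
We claim that $N'$ is generated by the $\tau_y$ $(y\in S_1)$.

Call the component of a quadratic part in $V_{S_0}\otimes V_1$ its mixed part.
For $t\in T_1\setminus\{t_0\}$, we can multiply $r_t$ by an element of the normal closure of \eqref{eq:Qrel} in $\Phi_1$ to get an element of $R'\cap\widetilde N$.
Its mixed part is $\eta_t$ plus a linear combination of the $\eps_{x_j}\wedge\alpha_{2+j}$.
For $a\in A_{2+j}$, the relator $\lambda_a$ also lies in $R'\cap\widetilde N$, and its mixed part is $-\eps_{x_j}\wedge\eps_a$.
Therefore the mixed parts of the elements of $R'\cap\widetilde N$ span $V_{S_0}\otimes V_1$.

By \eqref{eq:fox}, $Z=H_1(\widetilde N)$ is the free $\Lambda(\Phi_0)$-module on the $\tau_y$.
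Put $I=I_{\Phi_0}$.
An element of $\widetilde N\cap\Phi_1^{(2)}$ has class in $IZ$, and its image in $IZ/I^2Z=V_{S_0}\otimes V_1$ is its mixed part.
This is seen in the quotient $(Z/I^2Z)\rtimes V_{S_0}$ of $\Phi_1$, which has class two and exponent $p$.
By Nakayama's lemma, $R'\cap\widetilde N$ maps onto $IZ$.
So the $\tau_y$ span $H_1(N')$, which proves the claim and the first assertion of (2).

Let $H'\subset G'$ and $\widetilde H\subset\Phi_1$ be the preimages of $D$.
By the claim, $H_1(H')$ is finite.
Proposition \ref{prop:tri}(1) gives a decomposition
\[
H_1(R_1)_{\widetilde H}=Z'\oplus\F_p[[H\backslash G_1]]\,r_{t_0},
\]
where $Z'$ is the image of $R'$.
The cokernel of $Z'\to H_1(\widetilde H)$ is $H_1(H')$.
Hence the kernel of $H_1(R_1)_{\widetilde H}\to H_1(\widetilde H)$ projects onto a subgroup of finite index of $\F_p[[H\backslash G_1]]$.
This subgroup is infinite, since $D$ has infinite index in $Q$.
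By \eqref{eq:five}, the kernel is a quotient of $H_2(H)$.
Thus $H_2(H)$ is infinite, and (2) is proved.

\subsection{Proof of Theorem \ref{thm:str}(3)}

Let $N=\Ker(G\to G_1)$, the normal closure of $\tau_q$.
It maps onto $N_2$, and we have to show that this map is injective.
By Proposition \ref{prop:N2}, the $G$-equivariant map $H_2(N)\to H_2(N_2)$ is surjective.
By \eqref{eq:five}, it therefore suffices to show that $H_1(N)\to H_1(N_2)$ is injective.

Put $\Lambda=\Lambda(G_1)$, $I=I_{G_1}$ and $M=H_1(N)$.
The $\Lambda$-module $M$ is generated by the class of $\tau_q$. Let $\mathfrak b$ be the annihilator of this class.
By Proposition \ref{prop:N2} and (2), the annihilator of its image in $H_1(N_2)=\F_p[[G_1/H]]$ is
\[
\mathfrak a=\Lambda(\sigma_q-1)+\sum_{y\in S_1}\Lambda(\tau_y-1).
\]
We have $\sigma_q-1\in\mathfrak b\subset\mathfrak a$, and we must prove $\mathfrak b=\mathfrak a$.

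Lift the generator of $\Delta$ to an involution $\delta$ in the decomposition group at $q$.
It inverts $\tau_q$, and it acts trivially on $G_1=\Omega_{S_0\cup S_1}(F)$.
Hence it acts on $M$ by $-1$, and its fixed points provide a splitting $G/N^p[N,N]=M\rtimes G_1$.
Consequently $(M/I^2M)\rtimes H_1(G_1)$ is a quotient of $G$, of class at most two and exponent $p$.

For each $y\in S_1$, one of the relators $r_t$ $(t\in T^-)$ has quadratic part in $\eps_y\wedge\eps_q+\ext V_0$.
Evaluating it in this quotient, we find $b_y\in\mathfrak b$ with
\[
b_y\equiv\tau_y-1\mod I^2+\sum_{x\in S_0}\F_p(\tau_x-1).
\]
Since $b_y\in\mathfrak a$, we can write
\[
b_y=c_y(\sigma_q-1)+\sum_{y'\in S_1}c_{yy'}(\tau_{y'}-1)
\qquad(c_y,c_{yy'}\in\Lambda).
\]
As $s_q=0$, the image of $\sigma_q-1$ in $I/I^2=V_{S_0}\oplus V_1$ lies in $V_{S_0}$.
Comparing $V_1$-components, we see that the matrix $(c_{yy'})$ is the identity modulo $I$.
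It is therefore invertible, and $\tau_y-1\in\mathfrak b$ for every $y\in S_1$.
So $\mathfrak b=\mathfrak a$, and Theorem \ref{thm:str} is proved. \qed

\end{document}
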